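\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Med}{Med}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[On the extension of Lipschitz maps from finite sets]{On the extension of Lipschitz maps from finite sets and the Johnson--Lindenstrauss bound}
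\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of growth in the extension theorem of W. Johnson and J. Lindenstrauss. A Lipschitz map from an $n$-point subset of a metric space into a Hilbert space extends to the whole space with a loss of $O(\sqrt{\log n/\log\log n})$ in its Lipschitz constant, which matches their lower bound from 1984. The same holds for $2$-uniformly convex targets. Using a translation invariant substitute for the Mazur map, we also obtain it for $L_q$, $1\le q\le 2$, with a universal constant. We prove a matching lower bound for maps from $\ell_1$ to $\ell_1$, and conclude that the optimal quality of vertex cut sparsifiers with $k$ terminals is of order $\sqrt{\log k/\log\log k}$. Finally, we give the sharp estimate for extension from doubling sets into the same targets.
\end{abstract}

\maketitle

\section{Introduction}

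This paper is about the cost of extending a Lipschitz map which is defined on a finite set. We begin with the relevant quantities. Given a metric space $M$, a subset $A\subseteq M$ and a real Banach space $Y$, let $e(M,A,Y)$ be the infimum of all $K\geq 1$ such that every Lipschitz map $f\colon A\to Y$ has an extension $F\colon M\to Y$ with $\Lip(F)\le K\Lip(f)$. Set
\[e_n(M,Y)=\sup_{|A|\le n}e(M,A,Y)\ \text{ and }\ e_n(Y)=\sup_M e_n(M,Y).\]
We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Subscripts indicate that the constant depends on a parameter, and we always assume $n\ge3$.

W. Johnson and J. Lindenstrauss proved in \cite{JL} that
\begin{equation}\label{EqJL}
\sqrt{\frac{\log n}{\log\log n}}\lesssim e_n(\ell_2)\lesssim\sqrt{\log n}.
\end{equation}
Their dimension reduction lemma was devised in order to prove the second inequality. M. Mendel and A. Naor (\cite{MN06}) later deduced that inequality from the extension theorem of K. Ball (\cite{Ball}) and the Markov type estimates of \cite{NPSS}, and this allowed them to carry it over to $2$-uniformly convex targets. For arbitrary Banach targets, J. Lee and A. Naor obtained $e_n(Y)\lesssim \log n/\log\log n$ (\cite{LN}), while A. Naor and Y. Rabani showed that the supremum of $e_n(Y)$ over all $Y$ is at least of order $\sqrt{\log n}$ (\cite{NRab}). We refer to \cite[Section 1.2]{NRen} for a recent account. To our knowledge, neither side of \eqref{EqJL} has been improved. We show here that the lower estimate is the correct one.

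Our approach bears some resemblance to an idea of B. Braga and G. Lancien (\cite{BL}). They ask a map between Banach spaces to expand only those pairs for which $\|x-z\|\geq L\max\{\|x\|^\alpha,\|z\|^\alpha\}+L$. Thus the scale at which the map is examined grows with the distance to the origin, and the ratio $L$ is arbitrary. They also show that the Mazur map, rescaled by the distance to the origin, is Lipschitz and is well behaved in this sense at the rate $\alpha=1$. Both observations have analogues here, with the set $A$ in the role of the origin. To define an extension at a point $x$, we examine $f$ at the single scale $L\dist(x,A)$, and we let $L$ vary from point to point. This leads to the following notion.

\begin{definition}\label{DefRegular}
Let $X$ be a normed space and $N\in\N$. For $D\subseteq X$, write $D(x,t)=\{c\in D\mid \|x-c\|\le t\}$, and call $D$ \emph{locally finite} if all these sets are finite.
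\begin{enumerate}
\item A point $x\in X$ is \emph{$(\rho,N)$-regular for $D$} if
\[D(x,\rho)\neq\emptyset\ \text{ and }\ |D(x,4\rho)|\le e^N|D(x,\rho)|.\]
\item Let $\Lambda\geq1$. A nonempty closed set $A\subseteq X$ is \emph{$N$-regular at rate one with ratio $\Lambda$} if there are locally finite sets $D_j\subseteq A$, $j\in\Z$, with the following property: each $x\in X\setminus A$ is $(4^j,N)$-regular for $D_j$, for some $j$ with $4^j\le\Lambda\dist(x,A)$.
\end{enumerate}
\end{definition}

Let us indicate how this is used. For the targets considered below, extension from such a set costs at most a multiple of $\sqrt N+\Lambda^2$ (Theorem \ref{ThmRegular}). By the pigeonhole principle, an $n$-point set satisfies the definition with $\Lambda=4^m$ and $N$ of order $(\log n)/m$, and one can afford $m$ of order $\log\log n$. Gaining a factor by choosing among $\log\log n$ scales is not new: it goes back to \cite{FHRT} and \cite{LN}, where the cost of one scale is linear in $N$. Our main task is to make this cost $\sqrt N$, while the error remains proportional to the scale. We now state the results.

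\subsection{Uniformly convex targets}
A Banach space $Y$ is \emph{$2$-uniformly convex with constant $\kappa\geq 1$} if
\begin{equation}\label{EqConvex}
\Big\|\frac{u+v}{2}\Big\|^2+\frac1{\kappa^2}\Big\|\frac{u-v}{2}\Big\|^2\le\frac{\|u\|^2+\|v\|^2}{2}\ \text{ for all }\ u,v\in Y.
\end{equation}
Hilbert spaces satisfy this with $\kappa=1$. For $q\in(1,2]$, the spaces $L_q(\mu)$ and the Schatten class $S_q$ satisfy it with $\kappa=(q-1)^{-1/2}$ (see \cite{BCL}).

\begin{theorem}\label{ThmConvex}
Let $Y$ be $2$-uniformly convex with constant $\kappa$. Then
\[e_n(Y)\lesssim\kappa\sqrt{\frac{\log n}{\log\log n}}.\]
If $Y$ is infinite dimensional, then $e_n(\ell_\infty,Y)\gtrsim_\kappa\sqrt{\log n/\log\log n}$. In particular, $e_n(\ell_2)\asymp\sqrt{\log n/\log\log n}$.
\end{theorem}

\subsection{Mazur maps and cut sparsifiers}
For $Y=L_q$, the constant in Theorem \ref{ThmConvex} blows up as $q\to1$. In fact, until recently, the best estimate for $e_n(\ell_1)$ was the general bound of \cite{LN}. It has now been shown that $\ell_1$ has metric Markov cotype $2$ (\cite{OpenAI}), and feeding this into the argument of \cite{MN06} gives $e_n(\ell_1)\lesssim\sqrt{\log n}$. We do not use that result. Instead, we pass to a Hilbert space through a map of Mazur type, and we obtain the exact order.

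\begin{theorem}\label{ThmLq}
Let $q\in[1,2]$ and let $Y=L_q(\mu)$ be infinite dimensional. Then
\[e_n(\ell_1,Y)\asymp e_n(Y)\asymp\sqrt{\frac{\log n}{\log\log n}},\]
with constants independent of $q$ and $\mu$.
\end{theorem}

The case $q=1$ settles a problem about graphs. Let $G$ be a finite graph with nonnegative edge weights and let $T$ be a set of $k$ of its vertices. For $S\subseteq T$, let $h_G(S)$ be the least weight of a cut of $G$ which separates $S$ from $T\setminus S$. Following A. Moitra (\cite{Moitra}), a weighted graph $H$ on the vertex set $T$ is a \emph{cut sparsifier of quality $Q$} if
\[h_G(S)\le h_H(S)\le Q\,h_G(S)\ \text{ for all }\ S\subseteq T.\]
Let $Q_k$ be the least quality which can be achieved for all $G$ and $T$. Moitra proved that $Q_k\lesssim\log k/\log\log k$. K. Makarychev and Y. Makarychev proved in \cite{MM} that
\begin{equation}\label{EqMM}
Q_k=e_k(\ell_1,\ell_1),
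\end{equation}
and deduced that $Q_k\gtrsim\sqrt{\log k}/\log\log k$. So $Q_k$ was known to lie between this quantity and, through \cite{OpenAI}, $\sqrt{\log k}$. Theorem \ref{ThmLq} and \eqref{EqMM} improve both bounds and make them meet.

\begin{corollary}\label{CorSparsifiers}
For $k\geq3$, we have $Q_k\asymp\sqrt{\log k/\log\log k}$.
\end{corollary}

\subsection{Doubling sets}
A metric space is \emph{$\lambda$-doubling}, where $\lambda\geq2$, if each of its closed balls can be covered by at most $\lambda$ closed balls of half the radius. Extension from a $\lambda$-doubling subset costs $O(\log\lambda)$ for every Banach target (\cite[Theorem 1.6]{LN}). A. Naor and K. Ren improved this to $O_p(\sqrt{\log\lambda})$ when the ambient space is $L_p$ with $p\in[2,\infty)$ (\cite{NRen}). We restrict the target instead, and allow any ambient space.

\begin{theorem}\label{ThmDoubling}
Let $A$ be a $\lambda$-doubling subset of a metric space $M$. If $Y$ is $2$-uniformly convex with constant $\kappa$, then $e(M,A,Y)\lesssim\kappa\sqrt{\log\lambda}$. If $Y=L_q(\mu)$ with $q\in[1,2]$, then $e(M,A,Y)\lesssim\sqrt{\log\lambda}$. For each infinite dimensional $Y$ of either kind, the order $\sqrt{\log\lambda}$ is optimal.
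\end{theorem}

\section{Softening the Chebyshev center}\label{SectionCenter}

In this section we work at one scale. We show that a map whose oscillation is bounded at that scale can be approximated, near the regular points, by a locally Lipschitz map whose constant is of order $\sqrt N$.

Throughout this section and the next, we fix a normed space $X$, a locally finite set $D\subseteq X$, a number $\rho>0$ and an integer $N\geq2$. We let $G$ be the set of points which are $(\rho,N)$-regular for $D$, and we put
\[U=\{x\in X\mid\dist(x,G)<\rho\}.\]
If $x_0\in G$ and $\|x-x_0\|<\rho$, then $D(x_0,\rho)\subseteq D(x,2\rho)$ and $D(x,3\rho)\subseteq D(x_0,4\rho)$. Hence
\begin{equation}\label{EqGrowth}
D(x,2\rho)\neq\emptyset\ \text{ and }\ |D(x,3\rho)|\le e^N|D(x,2\rho)|\ \text{ for all }\ x\in U.
\end{equation}

\begin{proposition}\label{PropCenter}
Let $Y$ be $2$-uniformly convex with constant $\kappa$, let $r>0$, and let $g\colon D\to Y$ be such that
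\[\|c-c'\|\le7\rho\ \text{ implies }\ \|g(c)-g(c')\|\le r.\]
Then there is a map $Z\colon U\to Y$ with the following properties.
\begin{enumerate}
\item\label{ItemClose} $\|Z(x)-g(c)\|\le2r$ for all $x\in U$ and all $c\in D(x,4\rho)$.
\item\label{ItemLip} For all $x,z\in U$ with $\|x-z\|\le\rho/(4N)$,
\[\|Z(x)-Z(z)\|\le16\kappa\sqrt N\,\frac r\rho\,\|x-z\|.\]
\item\label{ItemHull} If $Y$ is a Hilbert space, then $Z(x)$ lies in the convex hull of $g(D(x,3\rho))$.
\end{enumerate}
\end{proposition}

A weighted average of the values of $g$ would give $N$ in place of $\sqrt N$. The Chebyshev center of these values, on the other hand, need not even be continuous in $x$. The map $Z$ lies between the two: it minimizes the usual exponential smoothing of the largest distance.

\begin{proof}
For $x\in U$ and $c\in D$, let
\[\theta_x(c)=\min\Big\{1,\Big(3-\frac{\|x-c\|}{\rho}\Big)_+\Big\}.\]
This function equals $1$ on $D(x,2\rho)$ and vanishes outside $D(x,3\rho)$. Moreover, $|\theta_x(c)-\theta_z(c)|\le\|x-z\|/\rho$. Put $\beta=N/(4r^2)$ and define
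\[\Psi_x(y)=\sum_{c\in D}\theta_x(c)^{2N}\exp\big(\beta\|y-g(c)\|^2\big),\ \text{ for }\ y\in Y.\]
The sum is finite, $\Psi_x$ is continuous, and $\Psi_x\geq1$ by \eqref{EqGrowth}.

Given $y,y'\in Y$, write
\[a_c=\beta\|y-g(c)\|^2,\quad b_c=\beta\|y'-g(c)\|^2,\quad \lambda_c=e^{(a_c+b_c)/2},\quad\eta=\frac{\beta\|y-y'\|^2}{4\kappa^2}.\]
Applying \eqref{EqConvex} to $y-g(c)$ and $y'-g(c)$, we get
\begin{equation}\label{EqMidpoint}
\Psi_x\Big(\frac{y+y'}2\Big)\le e^{-\eta}\sum_{c}\theta_x(c)^{2N}\lambda_c\ \text{ for all }\ x\in U.
\end{equation}
By the Cauchy--Schwarz inequality, the right-hand side is at most $e^{-\eta}\sqrt{\Psi_x(y)\Psi_x(y')}$. So every minimizing sequence for $\Psi_x$ is Cauchy, and $\Psi_x$ has a unique minimizer. We call it $Z(x)$.

\eqref{ItemClose} Let $c\in D(x,4\rho)$. Then $\|g(c)-g(c')\|\le r$ for all $c'\in D(x,3\rho)$. If $\|y-g(c)\|>2r$, then $\|y-g(c')\|>r$ for all these $c'$, and so $\Psi_x(y)>\Psi_x(g(c))$. Hence $y\neq Z(x)$.

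\eqref{ItemHull} The nearest point projection onto the convex hull of $g(D(x,3\rho))$ does not increase the distance to any point of that set. So it does not increase $\Psi_x$, and the claim follows from the uniqueness of the minimizer.

\eqref{ItemLip} Put $\eps=\|x-z\|/\rho\le1/(4N)$, and use the notation above with $y=Z(x)$ and $y'=Z(z)$. The finite set $S=D(x,3\rho)\cup D(z,3\rho)$ is contained in both $D(x,4\rho)$ and $D(z,4\rho)$. By \eqref{ItemClose}, we have $a_c,b_c\in[0,N]$, and therefore
\begin{equation}\label{EqLambda}
1\le\lambda_c\le e^N\ \text{ for all }\ c\in S.
\end{equation}
Equip $\R^S$ with the inner product $\langle\xi,\zeta\rangle=\sum_{c\in S}\xi(c)\zeta(c)\lambda_c$ and its norm $|\cdot|$, and consider the vectors $\xi=\theta_x^N$ and $\zeta=\theta_z^N$.

Since $y$ minimizes $\Psi_x$ and $y'$ minimizes $\Psi_z$, \eqref{EqMidpoint} gives $\Psi_x(y)\le e^{-\eta}|\xi|^2$ and $\Psi_z(y')\le e^{-\eta}|\zeta|^2$. Consequently,
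\[\langle\xi,\zeta\rangle=\sum_{c\in S}\big(\theta_x(c)^Ne^{a_c/2}\big)\big(\theta_z(c)^Ne^{b_c/2}\big)\le\sqrt{\Psi_x(y)\Psi_z(y')}\le e^{-\eta}|\xi||\zeta|,\]
and thus
\begin{equation}\label{EqAngleBelow}
|\xi-\zeta|^2\geq(1-e^{-\eta})\big(|\xi|^2+|\zeta|^2\big).
\end{equation}

We now bound $|\xi-\zeta|$ from above. By the mean value theorem,
\[(\xi(c)-\zeta(c))^2\le N^2\eps^2\big(\theta_x(c)^{2N-2}+\theta_z(c)^{2N-2}\big).\]
By \eqref{EqGrowth} and \eqref{EqLambda},
\[\sum_{c\in D(x,3\rho)}\lambda_c\le e^N|D(x,3\rho)|\le e^{2N}|D(x,2\rho)|\le e^{2N}|\xi|^2.\]
So H\"older's inequality yields
\[\sum_{c\in S}\theta_x(c)^{2N-2}\lambda_c\le\big(|\xi|^2\big)^{1-1/N}\Big(\sum_{c\in D(x,3\rho)}\lambda_c\Big)^{1/N}\le e^2|\xi|^2.\]
The same estimate holds for $z$ and $\zeta$. Hence
\begin{equation}\label{EqAngleAbove}
|\xi-\zeta|^2\le e^2N^2\eps^2\big(|\xi|^2+|\zeta|^2\big).
\end{equation}

Comparing \eqref{EqAngleBelow} and \eqref{EqAngleAbove}, we find $1-e^{-\eta}\le e^2N^2\eps^2\le1/2$. As $-\log(1-t)\le2t$ on $[0,1/2]$, it follows that
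\[\frac{N\|y-y'\|^2}{16\kappa^2r^2}=\eta\le2e^2N^2\eps^2.\]
Since $32e^2\le16^2$, this is the required inequality.
\end{proof}

\section{A Mazur map without a base point}\label{SectionMazur}

We now transfer Proposition \ref{PropCenter} to $L_q$, with no loss as $q\to1$. The homogeneous Mazur map from $\ell_2$ to $\ell_q$ is Lipschitz (\cite[Lemma 2.2]{BL}). For the power map $v\mapsto\mathrm{sign}(v)|v|^{2/q}$, this corresponds to a Lipschitz constant of order $r^{1-q/2}$ on the preimage of the ball of radius $r$ about the origin. Such an estimate is enough when the configuration has radius comparable to the scale under examination, as is the case for us. However, the center of our configuration moves with $x$, so we need a version in which no origin is singled out.

Let $q\in[1,3/2]$ and let $(\Omega,\mu)$ be a $\sigma$-finite measure space. For $s\in[1/2,3/2]$, put
\[I_s=\int_\R\frac{|e^{i\tau}-1|^2}{|\tau|^{1+s}}\,d\tau\le\frac2{2-s}+\frac8s\le18.\]
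A change of variables gives
\begin{equation}\label{EqSchoenberg}
\int_\R\frac{|e^{i\tau a}-e^{i\tau b}|^2}{|\tau|^{1+s}}\,d\tau=I_s|a-b|^s\ \text{ for all }\ a,b\in\R.
\end{equation}
Let $\mathcal H$ be the complex space $L_2(\Omega\times\R)$, viewed as a real Hilbert space. Define $\Theta\colon L_q(\mu)\to\mathcal H$ by
\[\Theta(u)(\omega,\tau)=\frac{e^{i\tau u(\omega)}-1}{\sqrt{I_q}\,|\tau|^{(1+q)/2}}.\]
This is the classical embedding of I. Schoenberg (\cite{Schoenberg}). By \eqref{EqSchoenberg},
\begin{equation}\label{EqTheta}
\|\Theta(u)-\Theta(v)\|=\|u-v\|_q^{q/2}.
\end{equation}

To return to $L_q(\mu)$, we use the pointwise median of three functions. For a finitely supported probability measure $\pi$ on $L_q(\mu)$, let
\[\Med(\pi)=\sum_{u,v,w}\pi(u)\pi(v)\pi(w)\med(u,v,w).\]
The next lemma says that $\Med$ obeys the same estimate as the power map.

\begin{lemma}\label{LemmaMedian}
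Let $q\in[1,3/2]$, let $S\subseteq L_q(\mu)$ be a finite set of diameter at most $r$, and let $\pi$ and $\pi'$ be probability measures on $S$. Then
\[\|\Med(\pi)-\Med(\pi')\|_q\le9\,r^{1-q/2}\Big\|\int\Theta\,d\pi-\int\Theta\,d\pi'\Big\|.\]
\end{lemma}

For $q=1$, taking the median of three amounts to applying $t\mapsto3t^2-2t^3$ to averaged level sets. As we recall them, the recent works \cite{CWX} and \cite{OpenAI} on $L_1$ rest on a nonlinear correction of averaged cuts of this kind, and we claim no novelty for that device. We first record the scalar estimate.

\begin{lemma}\label{LemmaScalar}
Let $q\in[1,3/2]$, and let $\sigma$ be a finitely supported signed measure on $\R$ of total mass zero. Write $\hat\sigma(\tau)=\int e^{i\tau t}\,d\sigma(t)$. Then, for all $a,b\in\R$,
\[\Big|\int\med(t,a,b)\,d\sigma(t)\Big|\le3|a-b|^{1-q/2}\Big(\frac1{I_q}\int_\R\frac{|\hat\sigma(\tau)|^2}{|\tau|^{1+q}}\,d\tau\Big)^{1/2}.\]
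\end{lemma}

\begin{proof}
Suppose $a\le b$. The function $\Sigma(s)=\sigma((s,\infty))$ is bounded and compactly supported, and $\int\Sigma(s)e^{i\tau s}\,ds=\hat\sigma(\tau)/(i\tau)$. Since $\med(t,a,b)=a+\int_a^b1_{\{s<t\}}\,ds$, the integral to be estimated equals $\int_a^b\Sigma(s)\,ds$. By Plancherel's theorem, the Cauchy--Schwarz inequality, and \eqref{EqSchoenberg} with exponent $2-q$,
\begin{align*}
\Big|\int_a^b\Sigma(s)\,ds\Big|&\le\frac1{2\pi}\int_\R\frac{|\hat\sigma(\tau)|}{|\tau|^{(1+q)/2}}\cdot\frac{|e^{i\tau b}-e^{i\tau a}|}{|\tau|^{(3-q)/2}}\,d\tau\\
&\le\frac{\sqrt{I_{2-q}}}{2\pi}\,|a-b|^{1-q/2}\Big(\int_\R\frac{|\hat\sigma(\tau)|^2}{|\tau|^{1+q}}\,d\tau\Big)^{1/2}.
\end{align*}
It remains to note that $\sqrt{I_qI_{2-q}}/(2\pi)\le3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemmaMedian}]
Let $\nu=\pi-\pi'$ and $\Delta=\int\Theta\,d\nu\in\mathcal H$. Let $h(\omega)=\|\Delta(\omega,\cdot)\|_{L_2(\R)}$, so that $\|h\|_2=\|\Delta\|$. Fix $v,w\in S$. Applying Lemma \ref{LemmaScalar} to the image of $\nu$ under $u\mapsto u(\omega)$, we obtain
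\[\Big|\sum_{u\in S}\nu(u)\med(u,v,w)\Big|\le3|v-w|^{1-q/2}\,h\ \text{ almost everywhere.}\]
Since $\frac1q=\frac{2-q}{2q}+\frac12$, H\"older's inequality shows that the $L_q$-norm of the left-hand side is at most
\[3\|v-w\|_q^{1-q/2}\|h\|_2\le3r^{1-q/2}\|\Delta\|.\]
Finally, the median is symmetric in its arguments, and
\[\pi^{\otimes3}-\pi'^{\otimes3}=\nu\otimes\pi\otimes\pi+\pi'\otimes\nu\otimes\pi+\pi'\otimes\pi'\otimes\nu.\]
Averaging the previous estimate over $v$ and $w$ in each of the three terms proves the lemma.
\end{proof}

From now on, we call $Y$ \emph{admissible with constant $\kappa$} if either it is $2$-uniformly convex with constant $\kappa$, or $Y=L_q(\mu)$ with $q\in[1,2]$ and $\kappa=9$. With $D$, $\rho$, $N$ and $U$ as in Section \ref{SectionCenter}, we have the following.

\begin{corollary}\label{CorOneScale}
Let $Y$ be admissible with constant $\kappa$ and let $f\colon D\to Y$ be $1$-Lipschitz. There is a map $F\colon U\to Y$ such that
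\begin{enumerate}
\item $\|F(x)-f(c)\|\le14\rho$ for all $x\in U$ and all $c\in D(x,3\rho)$, and
\item $\|F(x)-F(z)\|\le112\kappa\sqrt N\,\|x-z\|$ for all $x,z\in U$ with $\|x-z\|\le\rho/(4N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $Y$ is $2$-uniformly convex, apply Proposition \ref{PropCenter} with $g=f$ and $r=7\rho$. This also covers $L_q(\mu)$ for $q\in[3/2,2]$, whose constant is at most $\sqrt2$.

Let $Y=L_q(\mu)$ with $q\in[1,3/2]$. As $D$ is countable, we may assume that $\mu$ is $\sigma$-finite. By \eqref{EqTheta}, Proposition \ref{PropCenter} applies to $g=\Theta\circ f$ with $r=(7\rho)^{q/2}$, and gives a map $Z\colon U\to\mathcal H$. By its item \eqref{ItemHull}, we can choose for each $x\in U$ a probability measure $\pi_x$ on $f(D(x,3\rho))$ such that $Z(x)=\int\Theta\,d\pi_x$. Put $F(x)=\Med(\pi_x)$.

Pointwise, $\med(u,v,w)$ lies between $u$ and $v$. Hence, for $u,v,w\in f(D(x,3\rho))$ and $c\in D(x,3\rho)$,
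\[\|\med(u,v,w)-f(c)\|_q\le\|u-f(c)\|_q+\|v-f(c)\|_q\le12\rho.\]
This gives the first item. If $\|x-z\|\le\rho/(4N)$, then $\pi_x$ and $\pi_z$ are both supported in a set of diameter at most $7\rho$. So Lemma \ref{LemmaMedian} gives
\[\|F(x)-F(z)\|_q\le9(7\rho)^{1-q/2}\cdot16\sqrt N\,\frac{(7\rho)^{q/2}}{\rho}\,\|x-z\|=9\cdot112\sqrt N\,\|x-z\|.\qedhere\]
\end{proof}

\section{Regularity and extension}\label{SectionExtension}

We now put the scales together with a partition of unity of Whitney type. Changing scale costs a power of the ratio $\Lambda$, but this cost is added to $\sqrt N$ and does not multiply it.

\begin{theorem}\label{ThmRegular}
Let $X$ be a normed space and let $A\subseteq X$ be $N$-regular at rate one with ratio $\Lambda$, where $N\geq2$. If $Y$ is admissible with constant $\kappa$, then
\[e(X,A,Y)\le112\kappa\sqrt N+304\Lambda^2.\]
\end{theorem}

\begin{proof}
Let $f\colon A\to Y$ be $1$-Lipschitz, and write $\delta(x)=\dist(x,A)$ and $\rho_j=4^j$. Let $(D_j)_j$ be as in Definition \ref{DefRegular}. Let $G_j$ be the set of $(\rho_j,N)$-regular points for $D_j$, and let $U_j$ be its open $\rho_j$-neighborhood. Let $F_j\colon U_j\to Y$ be the map given by Corollary \ref{CorOneScale} for the restriction of $f$ to $D_j$. Define
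\[\varphi_j(x)=\Big(\min\Big\{1-\frac{2\dist(x,G_j)}{\rho_j},\ \frac{2\Lambda\delta(x)}{\rho_j}-1\Big\}\Big)_+,\]
with $\varphi_j=0$ if $G_j$ is empty. This function is $(2\Lambda/\rho_j)$-Lipschitz, and its closed support is contained in $U_j$. As $\delta\le\rho_j$ on $G_j$, we also have
\begin{equation}\label{EqSupport}
x\in\supp\varphi_j\ \text{ implies }\ \tfrac23\delta(x)\le\rho_j\le2\Lambda\delta(x).
\end{equation}
In particular, the supports form a locally finite family in $X\setminus A$. By Definition \ref{DefRegular}, for each $x\notin A$ there is $j$ with $\varphi_j(x)=1$. So $\Phi=\sum_j\varphi_j\geq1$ on $X\setminus A$. Set $F=f$ on $A$, and
\[F(x)=\frac1{\Phi(x)}\sum_j\varphi_j(x)F_j(x)\ \text{ for }\ x\notin A.\]

Fix $x\notin A$, let $J=\{j\mid x\in\supp\varphi_j\}$, and pick $c_x\in A$ with $\|x-c_x\|\le2\delta(x)$. For $j\in J$, there is a point in $D_j(x,2\rho_j)$ by \eqref{EqGrowth}. Passing through its image, and using Corollary \ref{CorOneScale} and \eqref{EqSupport}, we get
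\[\|F_j(x)-f(c_x)\|\le14\rho_j+2\rho_j+2\delta(x)\le19\rho_j\le38\Lambda\delta(x).\]
It follows that
\begin{equation}\label{EqNear}
\|F(x)-f(c_x)\|\le38\Lambda\delta(x)\ \text{ and }\ \|F_j(x)-F(x)\|\le76\Lambda\delta(x)\ \text{ for }\ j\in J.
\end{equation}

Let $z$ be close enough to $x$. Then $\varphi_j(z)=0$ for $j\notin J$, while $z\in U_j$ and $\|x-z\|\le\rho_j/(4N)$ for $j\in J$. Since $\sum_{j\in J}\varphi_j(x)(F_j(x)-F(x))=0$, we can write
\begin{align*}
F(z)-F(x)={}&\frac1{\Phi(z)}\sum_{j\in J}\varphi_j(z)\big(F_j(z)-F_j(x)\big)\\
&+\frac1{\Phi(z)}\sum_{j\in J}\big(\varphi_j(z)-\varphi_j(x)\big)\big(F_j(x)-F(x)\big).
\end{align*}
The first term has norm at most $112\kappa\sqrt N\|x-z\|$. By \eqref{EqSupport}, $\sum_{j\in J}\rho_j^{-1}\le2/\delta(x)$. Hence, by \eqref{EqNear}, the second term has norm at most $304\Lambda^2\|x-z\|$. So, with $K=112\kappa\sqrt N+304\Lambda^2$, the pointwise Lipschitz constant of $F$ is at most $K$ everywhere on $X\setminus A$.

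Now let $x,z\in X$ be arbitrary. If the segment $[x,z]$ misses $A$, then the pointwise estimate gives $\|F(x)-F(z)\|\le K\|x-z\|$. Otherwise, let $c\in A$ be a point of the segment. If $x\notin A$, then \eqref{EqNear} yields
\[\|F(x)-f(c)\|\le38\Lambda\delta(x)+\|c_x-c\|\le41\Lambda\|x-c\|,\]
and the resulting inequality is trivial if $x\in A$. The same holds for $z$. Adding the two, we get $\|F(x)-F(z)\|\le41\Lambda\|x-z\|\le K\|x-z\|$.
\end{proof}

Every metric space embeds isometrically into a normed space. So, in the next two proofs, we may assume that $M$ is a normed space $X$.

\begin{proof}[Proof of the upper bounds in Theorems \ref{ThmConvex} and \ref{ThmLq}]
Let $A\subseteq X$ be nonempty with $|A|\le n$, and put
\[m=\Big\lceil\frac{\log\log n}{12}\Big\rceil\ \text{ and }\ N=\Big\lceil\frac{\log n}m\Big\rceil+1.\]
Take $D_j=A$ for all $j$. Given $x\notin A$, let $i$ be the least integer with $4^i\geq\dist(x,A)$. Then $A(x,4^i)\neq\emptyset$ and
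\[\prod_{j=i}^{i+m-1}\frac{|A(x,4^{j+1})|}{|A(x,4^j)|}=\frac{|A(x,4^{i+m})|}{|A(x,4^i)|}\le n.\]
So one of the factors is at most $n^{1/m}\le e^N$. For the corresponding $j$, the point $x$ is $(4^j,N)$-regular for $A$, and $4^j\le4^m\dist(x,A)$. Therefore $A$ is $N$-regular at rate one with ratio $4^m$. Since $16^m\le16(\log n)^{1/4}$, Theorem \ref{ThmRegular} gives
\[e(X,A,Y)\le112\kappa\sqrt N+304\cdot16^m\lesssim\kappa\sqrt{\frac{\log n}{\log\log n}}.\qedhere\]
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{ThmDoubling}]
Lipschitz maps from $A$ to $Y$ extend to $\overline A$ without loss. Let $D_j$ be a maximal subset of $A$ whose points are at mutual distances greater than $4^j/2$. By the doubling property, $D_j$ is locally finite.

Given $x\notin\overline A$, choose $j$ with $4\dist(x,A)\le4^j<16\dist(x,A)$. By maximality, $D_j(x,4^j)\neq\emptyset$. The set $D_j(x,4^{j+1})$ lies in a ball of $A$ of radius $8\cdot4^j$. This ball is covered by at most $\lambda^5$ balls of radius $4^j/4$, and each of those contains at most one point of $D_j$. So $\overline A$ is $\lceil5\log\lambda\rceil$-regular at rate one with ratio $16$, and Theorem \ref{ThmRegular} applies.
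\end{proof}

\section{Lower bounds}\label{SectionLower}

It remains to show that our estimates cannot be improved. The scheme is that of \cite{JL}: one restricts a linear operator with no good linear extension to a fine net. For Hilbert targets, the resulting bound is theirs. The new point is the target $\ell_1$. There, as in \cite{FJS} and \cite{MM}, the operator is defined on a Euclidean section of $\ell_1^{2d}$, but we choose it so that no logarithm is lost.

\begin{proposition}\label{PropLower}
Let $d$ be a sufficiently large even integer. In each of the following two cases, there are a finite dimensional space $X$ and a subset $A$ of a $d$-dimensional subspace of $X$, with $|A|\le(9d)^{2d}$, such that the stated estimate holds.
\begin{enumerate}
\item\label{ItemLowerLq} If $Y=L_q(\mu)$ is infinite dimensional and $q\in[1,2]$, then $X=\ell_1^{2d}$ and $e(X,A,Y)\gtrsim\sqrt d$.
\item\label{ItemLowerConvex} If $Y$ is infinite dimensional and $2$-uniformly convex with constant $\kappa$, then $X=\ell_\infty^m$ for some $m$, and $e(X,A,Y)\gtrsim_\kappa\sqrt d$.
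\end{enumerate}
\end{proposition}

We need two lemmas. The first is a standard form of the discretization argument of \cite{JL}, and we include its short proof. Below, $B_E$ denotes the closed unit ball of $E$. Recall that if $\dim E=d$ and $\eps\in(0,1]$, then $B_E$ has an $\eps$-dense subset with at most $(3/\eps)^d$ elements.

\begin{lemma}\label{LemmaLinearize}
Let $E$ be a $d$-dimensional subspace of a finite dimensional normed space $X$, and let $A\subseteq B_E$ be $\eps$-dense in $B_E$. Let $T\colon E\to Y$ be linear with $\|T\|\le K$, and suppose that a $K$-Lipschitz map $F\colon X\to Y$ agrees with $T$ on $A$. Then there is a linear operator $S\colon X\to Y$ such that
\[\|S\|\le K\ \text{ and }\ \|S|_E-T\|\le3(d+1)K\eps.\]
\end{lemma}

\begin{proof}
Let $F_1$ be the convolution of $F$ with a smooth probability density supported in $\eps B_X$. Then $F_1$ is $C^1$ and $K$-Lipschitz, and $\|F_1(x)-Tx\|\le3K\eps$ for $x\in B_E$. The function $p(x)=(d+1)(1-\|x\|)_+/\vol(B_E)$ is a Lipschitz probability density on $E$, and $\int_E|\partial_vp|\le(d+1)\|v\|$ for $v\in E$. Put $S=\int_EF_1'(x)p(x)\,dx$, so that $\|S\|\le K$. For $v\in E$, integration by parts gives
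\[Sv-Tv=-\int_E\big(F_1(x)-Tx\big)\partial_vp(x)\,dx,\]
and the estimate follows.
\end{proof}

The second lemma provides bounded random vectors, inside a prescribed subspace, which can replace Gaussian ones. Its proof is an extreme point argument of a kind familiar from discrepancy theory.

\begin{lemma}\label{LemmaFlat}
Let $d$ be even and let $E\subseteq\R^{2d}$ be a $d$-dimensional subspace. There is a random vector $s$, defined on a finite probability space and with values in $E\cap[-1,1]^{2d}$, such that
\[\|s\|_2^2\geq d/2\ \text{ and }\ \E\langle s,x\rangle^2\le4\|x\|_2^2\ \text{ for all }\ x\in\R^{2d}.\]
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the compact set of all $s\in E\cap[-1,1]^{2d}$ with $\|s\|_2^2\geq d/2$. Let $P$ be a positive semidefinite matrix of trace $1$. Let $E'$ consist of the vectors of $E$ which are orthogonal to $d/2$ orthonormal eigenvectors of $P$ corresponding to its largest eigenvalues. Then $\dim E'\geq d/2$, and $\langle Ps,s\rangle\le(2/d)\|s\|_2^2$ for $s\in E'$. An extreme point $s$ of $E'\cap[-1,1]^{2d}$ has at least $\dim E'$ coordinates equal to $\pm1$. So $s\in\mathcal S$ and $\langle Ps,s\rangle\le4$.

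By the minimax theorem, the compact convex hull of $\{s\otimes s\mid s\in\mathcal S\}$ contains a matrix $B$ such that $\Tr(PB)\le4$ for all $P$ as above. This means that $\|B\|\le4$. Writing $B$ as a finite convex combination gives the law of $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropLower}]
\eqref{ItemLowerLq} By a theorem of B. Kashin (\cite{Kashin}), there are a universal constant $C_0$ and a $d$-dimensional subspace $E\subseteq\ell_1^{2d}$ on which $\|x\|_2\le C_0d^{-1/2}\|x\|_1$. Let $s$ be given by Lemma \ref{LemmaFlat}, and let $\Omega$ be its finite probability space. As $L_q(\Omega)$ is isometric to a $1$-complemented subspace of $Y$, we may take $L_q(\Omega)$ as the target. Define
\[T\colon x\in E\mapsto\langle s,x\rangle\in L_q(\Omega)\ \text{ and }\ R\colon\psi\in L_q(\Omega)\mapsto\E(\psi s)\in E.\]
Since $q\in[1,2]$, we have $\|T\|\le2C_0d^{-1/2}$ and $\|R\|\le2d$. Moreover, $\Tr(RT)=\E\|s\|_2^2\geq d/2$. Take $d$ large enough that $\|T\|\le1/16$.

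Let $\eps=1/(3d^2)$, and let $A$ be $\eps$-dense in $B_E$ with $|A|\le(9d^2)^d$. Suppose, for a contradiction, that $T|_A$ has a $(1/16)$-Lipschitz extension to $\ell_1^{2d}$. Lemma \ref{LemmaLinearize} gives an operator $S\colon\ell_1^{2d}\to L_q(\Omega)$ with $\|S\|\le1/16$ and $\|S|_E-T\|\le1/(8d)$.

The range of $RS$ lies in $E$, so its trace on $E$ equals its trace on $\R^{2d}$. Using the unit vector basis $(e_i)_i$ and the bound $|s_i|\le1$, we get
\[\Tr(RS|_E)=\sum_{i=1}^{2d}\E\big(s_i\,Se_i\big)\le2d\|S\|\le\frac d8.\]
On the other hand,
\[|\Tr(RS|_E)-\Tr(RT)|\le d\,\|R\|\,\|S|_E-T\|\le\frac d4.\]
These estimates contradict $\Tr(RT)\geq d/2$. Hence $e(\ell_1^{2d},A,Y)\geq\sqrt d/(32C_0)$.

\eqref{ItemLowerConvex} We use two classical facts about the $2$-summing norm $\pi_2$ (see \cite[Theorems 4.17 and 11.14]{DJT}). First, the identity of a $d$-dimensional space has $2$-summing norm $\sqrt d$. Second, by a theorem of B. Maurey, if $Y$ has cotype $2$, then every operator $S\colon\ell_\infty^m\to Y$ satisfies $\pi_2(S)\le C_Y\|S\|$, where $C_Y$ depends only on the cotype constant. Iterating \eqref{EqConvex} shows that our space $Y$ has cotype $2$ with constant $\kappa$.

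Every $d$-dimensional subspace of $Y$ embeds into some $\ell_\infty^m$ with distortion $2$. So there are a $d$-dimensional subspace $E\subseteq\ell_\infty^m$ and a linear map $T\colon E\to Y$ with $\|x\|/2\le\|Tx\|\le\|x\|$. Let $\eps=1/(12(d+1)\sqrt d)$, and let $A$ be $\eps$-dense in $B_E$ with $|A|\le(3/\eps)^d\le(9d)^{2d}$.

Suppose that $T|_A$ has a $K$-Lipschitz extension to $\ell_\infty^m$, where $1\le K\le\sqrt d$. Lemma \ref{LemmaLinearize} gives an operator $S$ with $\|S\|\le K$ and $\|Sx\|\geq\|x\|/4$ for $x\in E$. Thus $\sqrt d\le4\pi_2(S)\le4C_YK$, which proves the estimate.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{ThmConvex}, \ref{ThmLq} and \ref{ThmDoubling}]
All extension constants are at least $1$, so we may assume that $n$ and $\lambda$ are large. Let $d$ be the largest even integer with $(9d)^{2d}\le n$. Then $d\asymp\log n/\log\log n$, and Proposition \ref{PropLower} gives the lower bounds in Theorems \ref{ThmConvex} and \ref{ThmLq}. By comparison of volumes, every subset of a $d$-dimensional normed space is $5^d$-doubling. So the same proposition, applied with the largest even $d$ such that $5^d\le\lambda$, completes the proof of Theorem \ref{ThmDoubling}.
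\end{proof}

We close with two cases which our argument does not reach.

\begin{problem}
Let $p\in(1,2)$. M. Marcus and G. Pisier proved that $e_n(L_p,\ell_2)\lesssim_p(\log n)^{1/p-1/2}$ (\cite{MP}), while the lower bound from \cite{JL} is of order $(\log n/\log\log n)^{1/p-1/2}$. Theorem \ref{ThmLq} shows that the lower bound is the right one at the endpoint $p=1$. Is this so for every $p\in(1,2)$?
\end{problem}

\begin{problem}
Does the estimate $e_n(L_q)\lesssim_q\sqrt{\log n/\log\log n}$ hold for $q\in(2,\infty)$? By \cite{NRab}, it cannot hold with a universal constant for all Banach targets.
\end{problem}

\begin{thebibliography}{FHRT03}

\bibitem[Bal92]{Ball}
K.~Ball.
\newblock Markov chains, {R}iesz transforms and {L}ipschitz maps.
\newblock {\em Geom. Funct. Anal.}, 2(2):137--172, 1992.

\bibitem[BCL94]{BCL}
K.~Ball, E.~Carlen, and E.~Lieb.
\newblock Sharp uniform convexity and smoothness inequalities for trace norms.
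\newblock {\em Invent. Math.}, 115(3):463--482, 1994.

\bibitem[BL23]{BL}
B.~M. Braga and G.~Lancien.
\newblock On the expansiveness of coarse maps between {B}anach spaces and geometry preservation.
\newblock arXiv preprint, October 2023.

\bibitem[CWX26]{CWX}
Cheng, Wang, and Xiang.
\newblock Preprint on the sharp metric cotype of $L_1$, 2026.

\bibitem[DJT95]{DJT}
J.~Diestel, H.~Jarchow, and A.~Tonge.
\newblock {\em Absolutely summing operators}.
\newblock Cambridge University Press, Cambridge, 1995.

\bibitem[FHRT03]{FHRT}
J.~Fakcharoenphol, C.~Harrelson, S.~Rao, and K.~Talwar.
\newblock An improved approximation algorithm for the $0$-extension problem.
\newblock In {\em Proceedings of the 14th ACM-SIAM Symposium on Discrete Algorithms}, pages 257--265, 2003.

\bibitem[FJS88]{FJS}
T.~Figiel, W.~Johnson, and G.~Schechtman.
\newblock Factorizations of natural embeddings of $\ell_p^n$ into $L_r$, {I}.
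\newblock {\em Studia Math.}, 89(1):79--103, 1988.

\bibitem[JL84]{JL}
W.~Johnson and J.~Lindenstrauss.
\newblock Extensions of {L}ipschitz mappings into a {H}ilbert space.
\newblock {\em Contemp. Math.}, 26:189--206, 1984.

\bibitem[Kas77]{Kashin}
B.~Kashin.
\newblock The widths of certain finite-dimensional sets and classes of smooth functions.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 41(2):334--351, 1977.

\bibitem[LN05]{LN}
J.~Lee and A.~Naor.
\newblock Extending {L}ipschitz functions via random metric partitions.
\newblock {\em Invent. Math.}, 160(1):59--95, 2005.

\bibitem[MM16]{MM}
K.~Makarychev and Y.~Makarychev.
\newblock Metric extension operators, vertex sparsifiers and {L}ipschitz extendability.
\newblock {\em Israel J. Math.}, 212(2):913--959, 2016.

\bibitem[MN06]{MN06}
M.~Mendel and A.~Naor.
\newblock Some applications of {B}all's extension theorem.
\newblock {\em Proc. Amer. Math. Soc.}, 134(9):2577--2584, 2006.

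\bibitem[Moi09]{Moitra}
A.~Moitra.
\newblock Approximation algorithms for multicommodity-type problems with guarantees independent of the graph size.
\newblock In {\em Proceedings of the 50th IEEE Symposium on Foundations of Computer Science}, pages 3--12, 2009.

\bibitem[MP84]{MP}
M.~Marcus and G.~Pisier.
\newblock Characterizations of almost surely continuous $p$-stable random {F}ourier series and strongly stationary processes.
\newblock {\em Acta Math.}, 152:245--301, 1984.

\bibitem[NPSS06]{NPSS}
A.~Naor, Y.~Peres, O.~Schramm, and S.~Sheffield.
\newblock Markov chains in smooth {B}anach spaces and {G}romov-hyperbolic metric spaces.
\newblock {\em Duke Math. J.}, 134(1):165--197, 2006.

\bibitem[NR17]{NRab}
A.~Naor and Y.~Rabani.
\newblock On {L}ipschitz extension from finite subsets.
\newblock {\em Israel J. Math.}, 219(1):115--161, 2017.

\bibitem[NR26]{NRen}
A.~Naor and K.~Ren.
\newblock Euclidean embedding, randomized clustering, and {L}ipschitz extension for finite and doubling subsets of $L_p$ when $p>2$.
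\newblock {\em Ars Inven. Anal.}, Paper No. 2, 60 pp., 2026.

\bibitem[Ope26]{OpenAI}
OpenAI.
\newblock Metric {M}arkov cotype two of $\ell_1$.
\newblock Preprint, \url{https://github.com/openai/math}, October 2026.

\bibitem[Sch38]{Schoenberg}
I.~Schoenberg.
\newblock Metric spaces and positive definite functions.
\newblock {\em Trans. Amer. Math. Soc.}, 44(3):522--536, 1938.

\end{thebibliography}

\end{document}
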